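# Minimal mass blow-up in infinite time on flat tori and metric graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every flat two-dimensional torus, we construct a smooth global solution of the focusing cubic nonlinear Schrödinger equation whose $H^\sigma$ norm grows like $(\log t)^\sigma$ for all $\sigma>0$. The same holds for the quintic equation on the circle. The solution has zero energy, and its mass is the smallest one for which the $H^1$ norm can be unbounded. At this mass and energy, no solution grows faster in $H^1$, and every solution whose $H^1$ norm tends to infinity obeys the same law. The construction also applies to metric graphs having a terminal edge, a pendant loop, or an attractive vertex of degree two.

## 1. Introduction

### 1.1. Setting and main results

Let $X$ be either a flat torus $\mathbb R^d/\Gamma$ with $d\in\{1,2\}$, or a metric graph with finitely many edges of finite or infinite length, in which case $d=1$. We study
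$$
iu_t-Hu+|u|^{p-1}u=0,\qquad p=1+\tfrac4d. \tag{1.1}
$$
On a torus, $H=-\Delta$. On a graph, $H=-\partial_{xx}$ with a $\delta$ coupling of strength $\gamma_v\in\mathbb R$ at each vertex $v$. This means that functions in $D(H)$ are continuous and that their outgoing derivatives at $v$ add up to $\gamma_vu(v)$. The flow conserves
$$
E(u)=\frac12\|\nabla u\|_{L^2}^2+\frac12\sum_v\gamma_v|u(v)|^2-\frac1{p+1}\|u\|_{L^{p+1}}^{p+1},\qquad M(u)=\frac12\|u\|_{L^2}^2 .
$$

Let $Q$ be the positive radial $H^1(\mathbb R^d)$ solution of $-\Delta Q+Q=Q^p$, and let $M_Q$ be its mass. On a torus, solutions of mass less than $M_Q$ are bounded in $H^1$ (see Lemma 4.1). Our main result is that global solutions can be unbounded at mass $M_Q$. We write $\ell$ for the length of a shortest nonzero vector of $\Gamma$.

**Theorem 1.1.** *Let $X=\mathbb R^d/\Gamma$, $d\in\{1,2\}$. There exists a solution $u\in C^\infty(\mathbb R\times X)$ of (1.1) with $M(u)=M_Q$ and $E(u)=0$ such that, for every $\sigma>0$,*
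$$
\|u(t)\|_{H^\sigma(X)}\underset{t\to+\infty}{\sim}\|Q\|_{\dot H^\sigma(\mathbb R^d)}\Big(\frac{2\log t}{\ell}\Big)^{\sigma}.
$$

**Corollary 1.2.** *The focusing cubic equation has a smooth global solution with $\|u(t)\|_{H^1}\to\infty$ on every flat torus of dimension at least two. The focusing quintic equation has one on every flat torus.*

Indeed, let $\pi$ be the orthogonal projection onto the span of two independent vectors (respectively, one nonzero vector) of the dual lattice. It maps the lattice onto a lattice, and it suffices to take $u(t,\pi x)$.

The next result shows that the logarithmic law is both optimal and universal.

**Theorem 1.3.** *Let $X$ be a torus as in Theorem 1.1, and let $u$ be any $H^1$ solution with $M(u)=M_Q$ and $E(u)\le0$. Then $u$ is global, and the following hold.*

1. *If $E(u)<0$, then $u$ is bounded in $H^1$.*
2. *$\limsup_{|t|\to\infty}\|\nabla u(t)\|_{L^2}/\log|t|\le\frac2\ell\|\nabla Q\|_{L^2}$.*
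3. *If $\|\nabla u(t)\|_{L^2}\to\infty$ as $t\to+\infty$, there are $C^1$ functions $\theta,\lambda,a$, with $a(t)$ convergent, such that*
$$
\Big\|u(t)-\frac{e^{i\theta(t)}}{\lambda(t)^{d/2}}\sum_{\nu\in\Gamma}Q\Big(\frac{\cdot-a(t)-\nu}{\lambda(t)}\Big)\Big\|_{H^1(X)}\lesssim\frac1{t(\log t)^2},
$$
$$
\frac{\ell}{\lambda(t)}=2\log t+\frac{13-d}{2}\log\log t+C_\Gamma+o(1).
$$
*The constant $C_\Gamma$ depends only on $\Gamma$.*

On a graph, a vertex can play the role of the periodicity.

**Theorem 1.4.** *Let $X$ be a metric graph, $e$ an edge ending at a vertex $v$, and $x_\star$ an interior point of $e$. Let $\ell$ be twice the distance from $v$ to $x_\star$ along $e$. Assume one of the following:*

*(a) $v$ has degree one and $\ell<|e|$;*

*(b) $v$ has degree two, $\gamma_v<0$ and $\ell<|e|$;*

*(c) $e$ is a loop, $v$ has degree three and $x_\star$ is the midpoint of $e$.*

*Then (1.1) has a solution $u\in C([0,\infty),H^1(X))$ with $M(u)=M_Q$ and $E(u)=0$ such that, as $t\to+\infty$,*
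$$
|u(t)|^2\rightharpoonup 2M_Q\,\delta_{x_\star},\qquad \|u_x(t)\|_{L^2}\sim\frac2\ell\|Q'\|_{L^2}\log t .
$$

Consider in particular the star graph with $N$ half-lines studied by Genoud, Le Coz and Royer [GLR]. For $N=2$ and $\gamma<0$, the minimal mass is $M_Q$, and case (b) gives a minimal mass solution blowing up in infinite time at any prescribed point other than the vertex. For all $N$ and $\gamma$, case (a) on the half-line gives an unbounded radial solution of mass $NM_Q$.

### 1.2. Minimal mass blow-up solutions

On $\mathbb R^d$, the threshold $M_Q$ was identified by Weinstein [We83], and Merle [Me93] classified finite-time blow-up at this mass. There, a solution with mass $M_Q$ and zero energy is a standing wave. Minimal mass blow-up in finite time was obtained on the circle by Ogawa and Tsutsumi [OT], and on plane domains by Burq, Gérard and Tzvetkov [BGT03]. Raphaël and Szeftel [RS] and Le Coz, Martel and Raphaël [LMR] treated equations without pseudo-conformal symmetry. On star graphs, blow-up at the vertex was constructed in [GLR], and blow-up inside an edge by Buratti, Genoud and Georgiev [BGG]. All these solutions have a finite lifespan.

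The closest antecedent of our results is due to Martel and Raphaël [MR]. On $\mathbb R^2$, they constructed a global solution made of $k\ge2$ interacting bubbles, with mass $kM_Q$ and with $\|\nabla u(t)\|_{L^2}$ of order $\log t$. The idea that an exponentially small interaction can produce this growth is theirs. Here a single bubble interacts with its periodic images or with its reflection at a vertex. This is why the phenomenon appears already at mass $M_Q$, and on compact spaces.

### 1.3. Growth of Sobolev norms

Bourgain [Bo] asked whether the periodic nonlinear Schrödinger equation has global solutions with unbounded Sobolev norms. For the cubic equation on $\mathbb T^2$, growth by an arbitrarily large finite factor was proved in [CKSTT, GK]. Unbounded orbits are known for modified nonlinearities [Ha], on $\mathbb R\times\mathbb T^2$ [HPTV], and for the Szegő equation [GG].

As far as we know, Theorem 1.1 gives the first unbounded global solution of a pure power Schrödinger equation on a flat torus. It answers the question for the focusing sign. The question is most often asked for the defocusing equation or for small data, and our method says nothing in those cases. We also leave open the uniqueness of the solution in Theorem 1.1.

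### 1.4. Main idea of the construction

A bubble of width $\lambda$ has an interaction energy $-K/\lambda^2$, where $K\approx e^{-\ell/\lambda}$. Formally,
$$
E\approx\tfrac18\|yQ\|_{L^2}^2\,\dot\lambda^2-K/\lambda^2 .
$$
At zero energy, $\lambda$ therefore needs an infinite time to vanish.

We justify this picture without a refined blow-up profile or an energy-virial functional. At mass $M_Q$, the conservation laws alone bound the square of the rescaled remainder by $K$. The force acting on the scale is $\lambda\partial_\lambda K\sim(\ell/\lambda)K$, so it dominates all terms that are quadratic in the remainder. This gives a Riccati equation that is valid for every concentrated solution with $M=M_Q$ and $E\le0$. Both existence and rigidity follow from it.

Bounding the remainder by the interaction through the energy is an idea we take from Jendrej and Lawrie [JL] and Jendrej, Kowalczyk and Lawrie [JKL]. The backward construction followed by a compactness argument goes back to Merle [Me90].

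### 1.5. Organization of the paper and notation

Section 2 states the intermediate results and deduces the theorems from them. These results are proved in Sections 3 to 6.

We write $\|\cdot\|$ for the $L^2$ norm, $(u,v)=\operatorname{Re}\int u\bar v$, and $\langle\cdot,\cdot\rangle$ for the corresponding duality. The relation $f\simeq g$ means $f\lesssim g\lesssim f$, and $f\sim g$ means $f/g\to1$. Unless another limit is indicated, $o(1)$ is a quantity bounded by a function of $\lambda$ alone that tends to $0$ with $\lambda$. We set
$$
\Lambda=\tfrac d2+y\cdot\nabla,\qquad c_0=\|yQ\|,\qquad D=\lambda\partial_\lambda .
$$

## 2. Outline of the proof

### 2.1. Functional setting and Cauchy problem

On a graph, functions in $H^1(X)$ are required to be continuous at the vertices. We use the following standard facts; see [Ca, Chapter 3], [BGT04] and [BG].

Each $u_0\in H^1(X)$ generates a unique maximal solution in $C(I,H^1)\cap C^1(I,(H^1)^*)$. It conserves $M$ and $E$, and it continues as long as its $H^1$ norm stays bounded. For $d=1$, uniqueness holds in $L^\infty_{\rm loc}(I,H^1)$. On a torus, smoothness is propagated. More precisely, on a bounded time interval the $H^k$ norm is controlled by its value at one time and by the supremum of the $H^1$ norm.

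For $0<\lambda\le1$, define
$$
S_\lambda=\lambda^2E+M,\qquad \|g\|_{k,\lambda}^2=\sum_{j\le k}\lambda^{2j}\|\nabla^jg\|^2,\qquad \|g\|_\lambda=\|g\|_{1,\lambda}.
$$
The Sobolev inequalities give $\|g\|_{L^r}\lesssim\lambda^{d/r-d/2}\|g\|_\lambda$ for $2\le r<\infty$, and also for $r=\infty$ when $d=1$.

The centre $a$ of the bubble varies in a set $A$.

- On a torus, $A=X$.
- In cases (a) and (b), we identify a point of $e$ with its distance to $v$. The set $A$ is a short open interval around $x_\star$, and $\ell$ stands for $\ell(a)=2a$.
- In case (c), we consider only functions that are invariant under the reflection of the loop, a class preserved by the flow. Then $A=\{x_\star\}$, and all statements about variations of $a$ are void.

For an exponentially decaying function $g$ on $\mathbb R^d$, let
$$
[g](x)=\chi(x-a)\,\lambda^{-d/2}g\big((x-a)/\lambda\big).
$$
Here $\chi$ is a fixed even cut-off, equal to $1$ near $0$, whose support is so small that $[g]$ lives in a Euclidean ball of $X$.

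### 2.2. Blow-up profile

**Proposition 2.1.** *There are $\eta,c>0$, $\alpha\ge0$ and a smooth family of real functions $W=W_{\lambda,a}\in D(H)$, defined for small $\lambda$ and for $a$ in a neighbourhood of $\overline A$, with the following properties. Set*
$$
\Psi=S_\lambda'(W),\qquad K=M_Q-S_\lambda(W),\qquad m=M(W)-M_Q .
$$

1. *The function $W-[Q]$ is supported in a fixed compact set. Together with its derivatives of any fixed order in $(x,\lambda,a)$, taken edge by edge, it is $O(e^{-c/\lambda})$.*
2. *As $\lambda\to0$, uniformly in $a$, and for some constant $c_1>0$,*
$$
K\sim c_1\lambda^\alpha e^{-\ell/\lambda},\qquad DK\sim\frac\ell\lambda K,\qquad \lambda|\nabla_aK|\lesssim K. \tag{2.1}
$$
3. *$\|\Psi\|+\|D\Psi\|+|m|+|Dm|\lesssim K^{1/2+\eta}$.*

*On a torus, $W$ is the periodization of $\lambda^{-d/2}Q((\cdot-a)/\lambda)$ and $\alpha=(d-1)/2$. Moreover, $|m|+\|\Psi\|_{k,\lambda}+\|D\Psi\|_{k,\lambda}\lesssim_kK^{3/4}$ for every $k$.*

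We put $Z=-DW$. By part 1, $Z$ is exponentially close to $[\Lambda Q]$.

### 2.3. Modulation parameters

We decompose solutions as
$$
u=e^{i\theta}(W_{\lambda,a}+h),\qquad (h,i[Q])=(h,[|y|^2Q])=(h,[y_jQ])=0\quad(1\le j\le d). \tag{2.2}
$$

**Proposition 2.2.** *There is $C>0$ such that the following holds when $\delta_0$ and $\lambda_0$ are small enough. Suppose that $\delta=\|u-e^{i\theta'}W_{\lambda',a'}\|_{\lambda'}\le\delta_0$, with $\lambda'\le\lambda_0$ and $a'\in A$. Then $u$ has a decomposition (2.2) with*
$$
\|h\|_\lambda+|\theta-\theta'|+|\log(\lambda/\lambda')|+|a-a'|/\lambda'\le C\delta .
$$
*Counting $\theta$ modulo $2\pi$, there is at most one decomposition (2.2) with $\lambda\le2\lambda_0$ and $\|h\|_\lambda\le C\delta_0$. Along a solution, the parameters are $C^1$ in time.*

We call a solution *trapped* at time $t$ if $M(u)=M_Q$, $E(u)\le0$, and (2.2) holds at that time with $\lambda<\lambda_0$, $a\in A$ and $\|h\|_\lambda<\delta_0$. This is an open condition in $t$.

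### 2.4. The reduced dynamics

For a trapped solution, set
$$
B=\frac{\sqrt2\,(h,iZ)}{c_0\sqrt K},\qquad \Omega=\frac{\sqrt2\,\ell\sqrt K}{c_0\lambda^3}.
$$

**Proposition 2.3.** *If $\delta_0$ and $\lambda_0$ are small enough, every trapped solution satisfies*
$$
\|h\|_\lambda^2+\lambda^2|E(u)|\lesssim K,\qquad |B|\lesssim1, \tag{2.3}
$$
$$
\dot B=\Omega\,(B^2-1+o(1)),\qquad \dot K=-2\Omega K\,(B+o(1)), \tag{2.4}
$$
$$
\dot\lambda=-\frac{2\lambda^2}{\ell}\Omega\,(B+o(1)),\qquad |\dot a|\lesssim\lambda^2\Omega,\qquad|\lambda^2\dot\theta-1|\lesssim\sqrt K. \tag{2.5}
$$

It is convenient to introduce $\Xi=K^{-1/2}(\log K^{-1/2})^{-3}$. Since $\log K^{-1/2}\sim\ell/(2\lambda)$, equation (2.4) gives
$$
\dot\Xi=\frac{8\sqrt2}{c_0\ell^2}\,(B+o(1)). \tag{2.6}
$$

**Lemma 2.4.** *Let $u$ be trapped for all large $t$, with $\lambda(t)\to0$. Then $E(u)=0$, $B(t)\to1$, and $a(t)$ converges. With $\ell$ evaluated at the limit point,*
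$$
\Xi(t)\sim\frac{8\sqrt2}{c_0\ell^2}\,t,\qquad \frac1{\lambda(t)}\sim\frac2\ell\log t .
$$

*Proof.* Since $K/\lambda^2\to0$, (2.3) gives $E(u)=0$. Introduce the time $\tau$ defined by $d\tau=\Omega\,dt$. We have $|d\log K/d\tau|\lesssim1$ and $K\to0$, so $\tau\to\infty$.

Fix $\varepsilon\in(0,\frac12)$, and consider times so large that the $o(1)$ terms in (2.4) are less than $\varepsilon/2$ in absolute value. If $B\ge1+\varepsilon$ at such a time, then $dB/d\tau\ge\varepsilon$ from then on, which contradicts the boundedness of $B$.

Next, $dB/d\tau\le-\varepsilon/2$ whenever $-\frac12\le B\le1-\varepsilon$. So if $B\le1-\varepsilon$ at such a time, then $B\le-\frac12$ for all sufficiently large times. In that case $K$ increases, which contradicts $K\to0$. Hence $B\to1$.

By (2.5), we eventually have $|\dot a|\lesssim-\dot\lambda$, so $a$ converges. Integrating (2.6) gives the asymptotics of $\Xi$, and taking logarithms gives that of $\lambda$. ∎

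### 2.5. Approximate solutions

On a torus, set $x_\star=0$. For large $n$, let $u_n$ be the solution with final data
$$
\big(M_Q/M(W)\big)^{1/2}\,W,\qquad W=W_{1/n,x_\star}.
$$
Its mass is $M_Q$. For $\lambda=1/n$, Taylor's formula and Proposition 2.1 give
$$
\lambda^2E(u_n)=S_\lambda(u_n)-M_Q=-K+O(|m|\,\|\Psi\|+m^2)<0 .
$$
By Proposition 2.2, $u_n$ is trapped at the final time, with $\|h\|_\lambda=O(|m|)$. Its normalized parameters differ from $(0,1/n,x_\star)$ by $O(|m|)$. By (2.1), this changes $K$ only by a factor $1+o(1)$. In particular, $B=o(1)$ at the final time.

Fix $\lambda_1<\lambda_0$ so small that all the $o(1)$ terms in (2.4)–(2.6) are less than $1/10$ in absolute value for $\lambda\le\lambda_1$. We follow $u_n$ backward in time. By (2.3), it remains trapped as long as $\lambda\le\lambda_1$ and $a\in A$, if $\lambda_1$ is small enough.

*First phase.* While $|B|\le\frac12$, we have $\dot B\le-\Omega/2$. Thus $B$ increases backward in time, and this phase has $\int\Omega\,dt\le2$. During it, $\log K$ and $1/\lambda$ vary by $O(1)$, and $a$ varies by $O(\lambda^2)$. Therefore $\Omega$ stays comparable to its final value, and $B$ reaches $\frac12$ in finite time.

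*Second phase.* Since $\dot B<0$ when $B=\frac12$, the inequality $B\ge\frac12$ persists backward in time. Then (2.5) and (2.6) give
$$
\dot\lambda<0,\qquad|\dot a|\lesssim|\dot\lambda|,\qquad\dot\Xi\simeq1 .
$$
Hence $|a-x_\star|\lesssim\lambda$, which keeps $a$ in $A$ if $\lambda_1$ is small. Moreover, $\lambda$ reaches $\lambda_1$ in finite time.

Translate time so that $\lambda=\lambda_1$ at $t=0$, and let $[0,T_n]$ be the second phase. Uniformly in $n$,
$$
\Xi_n(t)\simeq1+t,\qquad |a_n(t)-x_\star|\lesssim\lambda_n(t),\qquad\|h_n(t)\|_{\lambda_n}\lesssim\sqrt{K_n(t)}\qquad(0\le t\le T_n). \tag{2.7}
$$
Since $\lambda_n(T_n)\to0$, we have $T_n\to\infty$.

On a torus, $u_n$ is smooth and even. Uniqueness in Proposition 2.2 and continuity then give $a_n\equiv0$.

**Proposition 2.5.** *On a torus, for each odd $k\ge5$ there are $\lambda_k,C_k>0$, independent of $n$, such that $\|h_n(t)\|_{k,\lambda_n}\le C_kK_n(t)^{1/4}$ whenever $t\in[0,T_n]$ and $\lambda_n(t)\le\lambda_k$.*

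### 2.6. Proof of the main theorems

*Proof of Theorem 1.3.* By Lemma 4.1 below and Proposition 2.2, there is $R>0$ such that $u$ is trapped whenever $\|\nabla u(t)\|\ge R$. At such times, $\lambda\|\nabla u\|=\|\nabla Q\|+o(1)$ by (2.3).

If $E(u)<0$, the inequality $|E(u)|\lesssim K/\lambda^2$ bounds $\lambda$ from below. This proves part 1.

In general, (2.6) gives $|\dot\Xi|\lesssim1$ on the set where $\|\nabla u\|\ge R$, and $\Xi$ is bounded when $\|\nabla u\|=R$. Hence $\Xi\lesssim1+|t|$ on that set. It follows that $u$ is global, and taking logarithms gives part 2.

In part 3, Lemma 2.4 applies. With $z=\ell/\lambda$, (2.1) turns its conclusion into
$$
z^{\frac{d-1}4-3}e^{z/2}\sim C\,t,
$$
where $C>0$ depends only on $\Gamma$. This gives the expansion of $\ell/\lambda$. Finally, $\|h\|_{H^1}\lesssim\sqrt K/\lambda\simeq t^{-1}(\log t)^{-2}$. ∎

*Proof of Theorems 1.1 and 1.4.* By (2.7), on every compact time interval, $\lambda_n$ is bounded below and $u_n$ is bounded in $H^1$. By (2.5), the parameters are equi-Lipschitz there.

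On a torus, $u_n$ is also bounded in every $H^k$ on compact time intervals. To see this, use (2.7) to choose $t_k$, independent of $n$, such that $\lambda_n\le\lambda_k$ on $[t_k,T_n]$. Apply Proposition 2.5 for $t\ge t_k$, and propagation of regularity on $[0,t_k]$.

Along a subsequence, the parameters converge locally uniformly, and $u_n(t)\rightharpoonup u(t)$ in $H^1$ for every $t\ge0$. By local compactness, $u$ solves (1.1). It is smooth on a torus. On a graph, it is the solution of Section 2.1, by uniqueness in $L^\infty_{\rm loc}H^1$.

The decomposition (2.2) and the bounds (2.7) pass to the limit. In particular, $\lambda(t)\to0$, $a(t)\to x_\star$ and $\|h(t)\|_\lambda\to0$. Letting $t\to\infty$ in the conservation of mass gives $M(u)=M_Q$. Therefore $u_n(0)\to u(0)$ strongly in $L^2$, hence also in $L^{p+1}$ and at the vertices. It follows that $E(u)\le\liminf E(u_n)\le0$.

Thus $u$ is trapped for large $t$. Lemma 2.4 gives $E(u)=0$ and $1/\lambda\sim\frac2\ell\log t$, which proves Theorem 1.4.

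On a torus, $u$ extends to all negative times by Theorem 1.3, and it remains smooth. By Proposition 2.5, $\|h(t)\|_{k,\lambda}\to0$ for every $k$. Finally, $\lambda^{2\sigma}\|W\|^2_{\dot H^\sigma(X)}$ is a Riemann sum for $\|Q\|^2_{\dot H^\sigma(\mathbb R^d)}$. Theorem 1.1 follows. ∎

## 3. Construction of the profile

We prove Proposition 2.1. Recall that $Q$ is radially decreasing and that all its derivatives are $O(Q)$. As $r\to\infty$,
$$
Q(r)\sim c_Q\,r^{-(d-1)/2}e^{-r},\qquad Q'(r)\sim-Q(r).
$$
For $d=1$, $Q(y)=3^{1/4}\operatorname{sech}^{1/2}(2y)$, so that $Q'/Q=-\tanh2y$.

We use the variable $y=(x-a)/\lambda$ and set $z=\ell/\lambda$. We write $W=\lambda^{-d/2}w$ and $\Psi=\lambda^{-d/2}\psi$, so that $\psi=-\Delta_yw+w-w^p$. Integrals in this section are taken in the rescaled variable. In each case, we choose a cell $\mathcal C\subset X$ that does not depend on $\lambda$ and contains $\{|y|\le z/2\}$. On this cell, $w=Q+R$.

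**Torus.** The cell is the Voronoi cell of $a$, and
$$
R(y)=\sum_{\nu\in\Gamma\setminus\{0\}}Q(y-\nu/\lambda).
$$

**Cases (a) and (b).** Let $N\in\{1,2\}$ be the degree of $v$. The cell is a fixed segment $[0,x_1]$ of $e$, with $2\sup A<x_1<|e|$. On $e$, we take
$$
w=Q(y)+r\,Q(y+z),\qquad 1+r=\frac2{N+\gamma_v\lambda\coth z}.
$$
If $N=2$, we take $w=(1+r)Q(x/\lambda+z/2)$ on the other branch at $v$, where $x$ is the distance to $v$. Then $w$ is continuous at $v$. The vertex condition reads
$$
(2-N(1+r))\tanh z=\gamma_v\lambda(1+r),
$$
and it holds by the choice of $r$. In case (a), $r\to1$. In case (b), $r\sim|\gamma_v|\lambda/2$.

**Case (c).** The cell is the loop $\{|y|\le z/2\}$. On it, we take
$$
w=Q(y)+r\,Q(z/2)\frac{\cosh y}{\cosh(z/2)},\qquad r=\frac{2\tanh z-1-\gamma_v\lambda}{2\tanh(z/2)+1+\gamma_v\lambda}.
$$
On the third branch, we take $w=(1+r)Q(z/2)e^{-x/\lambda}$. Again $w$ is continuous. The vertex condition reads
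$$
2\tanh z-2r\tanh(z/2)-(1+r)=\gamma_v\lambda(1+r),
$$
and it holds by the choice of $r$. Here $r\to\frac13$.

On a graph, we finally multiply $w$ by a fixed smooth cut-off. It equals $1$ near $\mathcal C$, which contains $v$, and it is supported in a small neighbourhood of $\mathcal C$. Then $W\in D(H)$. In all three cases, $r>0$ and $|Dr|+\lambda|\partial_ar|\lesssim r$. Part 1 of the proposition is clear from the formulas.

**Pointwise bounds.** In every case, on $\mathcal C$,
$$
Q\lesssim q_0:=e^{-|y|},\qquad |R|\lesssim q_1:=e^{-\max(|y|,\,z-|y|)} .
$$
On a torus, this holds because $|y-\nu/\lambda|\ge\max(|y|,z-|y|)$ for $y\in\mathcal C$ and $\nu\ne0$. Note that $q_1\le q_0$ and $q_0q_1\le e^{-z}$.

The function $-\Delta R+R$ is $O(q_1^p)$. Hence $\psi=-pQ^{p-1}R+O(q_0^{p-2}q_1^2)$ on $\mathcal C$. Since $p\ge3$, we obtain on $\mathcal C$
$$
\begin{aligned}
&\psi=O(e^{-z}),&&w^2=Q^2+O(e^{-z}),\\
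&\psi w=-pQ^pR+O(e^{-2z}),&&w^{p+1}=Q^{p+1}+(p+1)Q^pR+O(e^{-2z}).
\end{aligned}\tag{3.1}
$$

Outside $\mathcal C$, on a graph, $w=O(e^{-z/2})$. Where the cut-off equals $1$, we also have $\psi=O(e^{-5z/2})$. Where the cut-off varies, $w$ and $\psi$ are $O(e^{-(1/2+2\eta)z})$ for some fixed $\eta\in(0,\frac18)$.

All these regions have measure $O(z^d)$. The part of $\mathbb R^d$ outside the cell contributes $O(z^de^{-z})$ to $\int Q^2$, and $O(z^de^{-2z})$ to $\int Q^{p+1}$.

Applying $D$ or $\lambda\partial_a$ at fixed $x$ multiplies each pointwise bound by at most a power of $z+|y|$. The regions of integration are fixed in $x$ when $\lambda$ varies. On a graph they are also independent of $a$, and on a torus $K$ and $m$ do not depend on $a$. So all the error estimates may be differentiated, at the cost of a power of $z$.

**The interaction.** We have
$$
S_\lambda(W)=\frac12\int\psi w+\frac{p-1}{2(p+1)}\int w^{p+1},\qquad M_Q=\frac{p-1}{2(p+1)}\int_{\mathbb R^d}Q^{p+1}.
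$$
By (3.1), $K=\frac12\int_{\mathcal C}Q^pR$ up to an error $O(e^{-(1+\varepsilon)z})$, for some $\varepsilon>0$. The same bound holds for the first derivatives of this error under $D$ and $\lambda\partial_a$.

Let $g=Q^p*Q$. Extending the integral to $\mathbb R^d$ produces an error of the same kind, so
$$
2K=O(e^{-(1+\varepsilon)z})+\begin{cases}\sum_{\nu\ne0}g(\nu/\lambda)&\text{on a torus},\\[1mm] r\,g(z)&\text{in cases (a), (b)},\\[1mm] r\,\dfrac{Q(z/2)}{\cosh(z/2)}\displaystyle\int_{\mathbb R}Q^5\cosh y\,dy&\text{in case (c)}.\end{cases}
$$
The function $g$ is radial. By dominated convergence, as $z\to\infty$,
$$
g(z)\sim Q(z)\int Q^pe^{y_1}\,dy,\qquad g'(z)\sim-g(z).
$$
The lattice sum and its derivative are dominated by the shortest vectors. Since $Dz=-z$, we obtain (2.1), with $\alpha=(d-1)/2$ on a torus, $\alpha=1$ in case (b), and $\alpha=0$ in cases (a) and (c).

The bounds above also give $|m|+|Dm|\lesssim z^Ce^{-z}$ and
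$$
\|\Psi\|+\|D\Psi\|\lesssim z^C\big(e^{-z}+e^{-(1/2+2\eta)z}\big).
$$
This proves part 3. On a torus, the last term is absent, and the bound on $\psi$ in (3.1) holds for all its derivatives in $y$. This proves the final assertion. ∎

## 4. Modulation and linearized operators

**Lemma 4.1.** *On a torus, let $u_n\in H^1$ satisfy $M(u_n)\le M_Q$, $\sup E(u_n)<\infty$ and $\|\nabla u_n\|\to\infty$. Put $\lambda_n=\|\nabla Q\|/\|\nabla u_n\|$. Then $M(u_n)\to M_Q$, and there are $\theta_n,a_n$ such that $\|u_n-e^{i\theta_n}W_{\lambda_n,a_n}\|_{\lambda_n}\to0$.*

*Proof.* The functions $v_n=\lambda_n^{d/2}u_n(\lambda_n\cdot)$ are bounded in $H^1(\mathbb R^d/\lambda_n^{-1}\Gamma)$. By averaging over translations, we find a fundamental parallelepiped such that the $H^1$ norm of $v_n$ within distance $1$ of its boundary tends to $0$. Cutting off in this layer gives $\tilde v_n\in H^1(\mathbb R^d)$ with
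$$
M(\tilde v_n)\le M_Q,\qquad \|\nabla\tilde v_n\|\to\|\nabla Q\|,\qquad \limsup E(\tilde v_n)\le0 .
$$
The sharp Gagliardo–Nirenberg inequality [We83] reads
$$
E(v)\ge\tfrac12\|\nabla v\|^2\big(1-(M(v)/M_Q)^{2/d}\big).
$$
It gives $M(\tilde v_n)\to M_Q$ and $E(\tilde v_n)\to0$. Such a sequence converges to $Q$ in $H^1(\mathbb R^d)$, up to phases and translations [We86]. Scaling back proves the lemma. ∎

*Proof of Proposition 2.2.* Consider the scalar products in (2.2) as functions of $(\theta,\log\lambda,a/\lambda')$. At $(\theta',\lambda',a')$ they are $O(\delta)$. Their second derivatives are uniformly bounded in a fixed neighbourhood of this point.

Up to signs and to an error $o(1)+O(\delta)$, their Jacobian is the matrix of scalar products of $(iQ,\Lambda Q,\partial_jQ)$ with $(iQ,|y|^2Q,y_jQ)$. This matrix is diagonal, with entries
$$
\|Q\|^2,\qquad -c_0^2,\qquad-\tfrac12\|Q\|^2. \tag{4.1}
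$$
The inverse function theorem gives existence, the stated bound, and local uniqueness, all with uniform constants. In case (c), the condition involving $yQ$ holds by symmetry.

If there are two decompositions with small scales and small remainders, the two bubbles are close in $L^2$. Their normalized parameters are then close, and local uniqueness applies.

Finally, $u\in C^1(I,(H^1)^*)$, and the test functions in (2.2) depend smoothly on the parameters in $H^1$. So the parameters are $C^1$ in time. ∎

On $\mathbb R^d$, let $L_+=-\Delta+1-pQ^{p-1}$ and $L_-=-\Delta+1-Q^{p-1}$. A direct computation gives $L_-(|y|^2Q)=-4\Lambda Q$. By [We85] and [Kw], there is $\mu>0$ such that, for all $v=v_1+iv_2\in H^1(\mathbb R^d)$,
$$
\begin{aligned}
\langle L_+v_1,v_1\rangle+\langle L_-v_2,v_2\rangle\ge{}&\mu\|v\|_{H^1}^2\\
&-\mu^{-1}\Big((v_1,Q)^2+(v_1,|y|^2Q)^2+|(v_1,yQ)|^2+(v_2,Q)^2\Big).
\end{aligned}\tag{4.2}
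$$
On $X$, we consider the real-linear symmetric operator $L=S_\lambda''(W)$, given by
$$
Lh=\lambda^2Hh+h-\lambda^2W^{p-1}(p\operatorname{Re}h+i\operatorname{Im}h).
$$

**Lemma 4.2.** *There are $\mu',C>0$ such that, if $\lambda$ is small and $h$ satisfies the orthogonality conditions in (2.2), then*
$$
\langle Lh,h\rangle\ge\mu'\|h\|_\lambda^2-C(h,W)^2 .
$$

*Proof.* Take cut-offs with $\chi_1^2+\chi_2^2=1$, where $\chi_1$ is supported in a Euclidean ball around $a$ and equals $1$ on the support of $\chi(\cdot-a)$. Then
$$
\langle Lh,h\rangle=\sum_i\langle L\chi_ih,\chi_ih\rangle+O(\lambda^2\|h\|^2),
$$
and the same identity holds for $\|h\|_\lambda^2$.

In the term with $\chi_2$, the potential is $o(1)$ and the vertex contributions are $O(\lambda\|h\|_\lambda^2)$. To the term with $\chi_1$, we apply (4.2) after rescaling. The rescaled potentials differ from those of $L_\pm$ by $o(1)$ in $L^\infty$. The first scalar product in (4.2) equals $(h,W)+o(1)\|h\|$, and the others are $o(1)\|h\|$. Adding the two terms proves the lemma. ∎

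## 5. Modulation estimates

We prove Proposition 2.3. By the Sobolev inequalities,
$$
S_\lambda'(W+h)=\Psi+Lh+\mathcal N,\qquad \|\mathcal N\|\lesssim\|h\|_\lambda^2 .
$$

**Step 1: the remainder.** Since $M(u)=M_Q$,
$$
(h,W)=-m-\tfrac12\|h\|^2. \tag{5.1}
$$
Expanding the identity $S_\lambda(W+h)=M_Q+\lambda^2E(u)$ and using $E(u)\le0$, we get
$$
\tfrac12\langle Lh,h\rangle+\lambda^2|E(u)|=K-(\Psi,h)+O(\|h\|_\lambda^3).
$$
By Lemma 4.2 and (5.1),
$$
\|h\|_\lambda^2+\lambda^2|E(u)|\lesssim K+\|\Psi\|^2+m^2+\|h\|_\lambda^3 .
$$
For small $\delta_0$, the last term is absorbed, and (2.3) follows from Proposition 2.1.

**Step 2: the parameters.** Let $s$ be the rescaled time, $ds=\lambda^{-2}dt$. Equation (1.1) reads $iu_t=E'(u)$. Therefore
$$
h_s=-i(\Psi+Lh+\mathcal N)-i(\theta_s-1)(W+h)-W_s,\qquad W_s=-\frac{\lambda_s}\lambda Z+a_s\cdot\nabla_aW. \tag{5.2}
$$
Let $T$ be one of the test functions in (2.2). Differentiating $(h,T)=0$ gives
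$$
0=\langle\Psi+Lh+\mathcal N,iT\rangle-(\theta_s-1)(i(W+h),T)-(W_s,T)+(h,T_s). \tag{5.3}
$$
This is a linear system for $(\theta_s-1,\lambda_s/\lambda,a_s/\lambda)$. Up to signs, its matrix is within $o(1)$ of the diagonal matrix (4.1), and its right-hand side is $O(\sqrt K)$. Hence
$$
|\theta_s-1|+|\lambda_s/\lambda|+|a_s/\lambda|\lesssim\sqrt K. \tag{5.4}
$$

Set $\beta=(h,iZ)$, and take $T=[|y|^2Q]$ in (5.3). We have $(\Psi,iT)=0$, because $\Psi$ is real. We also have $L(iT)=-4iZ+o(1)$ in $L^2$, and $-(W_s,T)=-c_0^2\lambda_s/\lambda+o(1)\sqrt K$. The remaining terms are $O(K)$. Thus
$$
\frac{\lambda_s}\lambda=-\frac{4\beta}{c_0^2}+o(1)\sqrt K=-\frac{2\sqrt2}{c_0}\sqrt K\,(B+o(1)). \tag{5.5}
$$
Estimates (5.4) and (5.5) give (2.5).

**Step 3: the force.** We apply $D$ to the definitions $\Psi=\lambda^2E'(W)+W$ and $K=M_Q-S_\lambda(W)$. Since $\lambda^2E(W)=-K-m$, we obtain the exact identities
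$$
LZ=-2W+2\Psi-D\Psi,\qquad DK=2K+2m+(\Psi,Z). \tag{5.6}
$$
Both $W_s$ and $Z$ are real, so $(W_s,iZ)=0$. By (5.2),
$$
\beta_s=-(\Psi,Z)-(h,LZ)-(\mathcal N,Z)-(\theta_s-1)(W+h,Z)+(h,iZ_s).
$$
We have $(W,Z)=-Dm=O(\sqrt K)$, and $\|Z_s\|\lesssim\sqrt K$ by (5.4). So the last three terms are $O(K)$. By (5.6), (5.1) and Proposition 2.1,
$$
(h,LZ)=-2(h,W)+O(K)=2m+O(K).
$$
Using the second identity in (5.6), and then (2.1), we conclude that
$$
\beta_s=-DK+O(K)=-\frac\ell\lambda K\,(1+o(1)). \tag{5.7}
$$

**Step 4: conclusion.** By (2.1) and (5.4),
$$
K_s=\frac{\lambda_s}\lambda DK+a_s\cdot\nabla_aK=\frac\ell\lambda K\Big(\frac{\lambda_s}\lambda+o(1)\sqrt K\Big).
$$
Together with (5.5), this gives $\dot K=-2\Omega K(B+o(1))$. Finally, by (5.7),
$$
\dot B=\frac{\sqrt2\,\beta_s}{c_0\lambda^2\sqrt K}-\frac{B\dot K}{2K}=-\Omega(1+o(1))+\Omega B(B+o(1)).
$$
Since $B$ is bounded, (2.4) follows. ∎

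## 6. Uniform estimates in higher Sobolev norms

We prove Proposition 2.5. Here $X$ is a torus and $a\equiv0$. We drop the index $n$ and write $\|\cdot\|_k=\|\cdot\|_{k,\lambda}$. This is the usual $H^k$ norm on the dilated torus $\mathbb R^d/\lambda^{-1}\Gamma$, on which the Sobolev, interpolation and product inequalities hold uniformly in $\lambda$. Constants may depend on $k$.

Let $k=2j+1$ with $j\ge2$, and define
$$
\mathcal A=-iL,\qquad\mathcal E=\langle L\mathcal A^jh,\mathcal A^jh\rangle .
$$
In rescaled variables, $\mathcal A^j$ equals $(i\Delta)^j$ plus terms of order at most $2j-2$. Their coefficients are smooth and uniformly bounded together with their derivatives. By interpolation and (2.3),
$$
|\mathcal E|\lesssim\|h\|_k^2,\qquad \|h\|_k^2\le C\mathcal E+C'K . \tag{6.1}
$$

We argue backward from the final time, under the bootstrap assumption $\|h\|_k\le1$. Write (5.2) as $h_s=\mathcal Ah+G$, where
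$$
G=-i\Psi-i\mathcal N-i(\theta_s-1)(W+h)+\frac{\lambda_s}\lambda Z .
$$
For every smooth $g$, we have $\langle Lg,\mathcal Ag\rangle=0$. Moreover, $DL$ is a second-order operator with uniformly bounded smooth coefficients in rescaled variables. Therefore, by (5.4),
$$
|\mathcal E_s|\lesssim\sqrt K\,\|h\|_k^2+\|h\|_k\,\|\mathcal A^jG\|_1 . \tag{6.2}
$$

Phase invariance gives $\mathcal A(iW)=\Psi$, and (5.6) gives $\mathcal AZ=2iW-i(2\Psi-D\Psi)$. Since $j\ge2$, Proposition 2.1 yields
$$
\|\mathcal A^j(i\Psi)\|_1+\|\mathcal A^j(iW)\|_1+\|\mathcal A^jZ\|_1\lesssim K^{3/4}.
$$

For the nonlinear term, we use the Brezis–Gallouët inequality [BG] in the form
$$
\lambda^{d/2}\|h\|_{L^\infty}\lesssim\sqrt{\log\rho}\,\|h\|_1+\rho^{-1}\|h\|_2\qquad(\rho\ge2).
$$
With $\rho=K^{-1/2}$, it gives $\lambda^{d/2}\|h\|_{L^\infty}\lesssim\sqrt{K/\lambda}$. The term $\mathcal N$ is a polynomial in $W,h,\bar h$, at least quadratic in $(h,\bar h)$. So the product inequality gives $\|\mathcal N\|_k\lesssim\sqrt{K/\lambda}\,\|h\|_k$. Inserting these bounds in (6.2), we find
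$$
|\mathcal E_s|\lesssim\sqrt{K/\lambda}\,\|h\|_k^2+K^{3/4}\|h\|_k .
$$

Let $d\tau=\Omega\,dt\simeq\lambda^{-1}\sqrt K\,ds$. In this time variable,
$$
|\mathcal E_\tau|\lesssim\sqrt\lambda\,\big(\|h\|_k^2+\sqrt K\big).
$$
By (2.4) and (6.1), the quotient $F=\mathcal E/\sqrt K$ therefore satisfies
$$
F_\tau=(B+o(1))F+O\big(\sqrt\lambda\,(1+|F|)\big). \tag{6.3}
$$

At the final time, $\|h\|_k\lesssim|m|\lesssim K^{3/4}$ by the choice of data and Proposition 2.2. Hence $|F|\lesssim1$ at that time. The first phase of Section 2.5 has length at most $2$ in $\tau$, so Gronwall's lemma keeps $F$ bounded there.

In the second phase, $B\ge\frac12$. If $\lambda_k$ is small enough, (6.3) then gives $F_\tau>0$ whenever $F\ge1$ and $\lambda\le\lambda_k$. Thus $F$ remains bounded above as we go backward in time, as long as $\lambda\le\lambda_k$.

By (6.1), it follows that $\|h\|_k^2\lesssim\sqrt K$. After decreasing $\lambda_k$ if necessary, this strictly improves the bootstrap assumption, and the proposition follows. ∎
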